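\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amscd,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\DM}{DM}\DeclareMathOperator{\DTM}{DTM}
\DeclareMathOperator{\Shv}{Shv}\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hck}{Hck}\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Nt}{Nt}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Igs}{Igs}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\IndCoh}{IndCoh}
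\newcommand{\IQ}{\mathbb Q}\newcommand{\IZ}{\mathbb Z}
\newcommand{\IA}{\mathbb A}\newcommand{\IG}{\mathbb G}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\BB}{\mathfrak B}\newcommand{\Gg}{\mathcal G}
\newcommand{\bI}{\mathbf I}\newcommand{\bJ}{\mathbf J}\newcommand{\bT}{\mathbf T}
\newcommand{\wG}{\widehat G}\newcommand{\wT}{\widehat T}
\newcommand{\tame}{\mathrm{tame}}\newcommand{\BM}{\mathrm{BM}}

\begin{document}
\title{Motivic local Langlands and Chow groups of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the constructible side of Zhu's tame categorical local Langlands correspondence is obtained from a $\IQ$-linear category of motives, independent of $\ell$, by extending scalars and trivializing the Tate twist. As a result, relations on the spectral side become rational equivalences on the special fibers of proper Hodge type Shimura varieties. After localizing at a generic Satake parameter, we prove the conjectures of Tate, Beilinson and Parshin for these special fibers, in the form given by Jannsen. This holds at every parahoric level and for all Kottwitz--Rapoport strata when the group is unramified, and for splitting models when it is essentially unramified.
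\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Three conjectures govern the rational Chow theory of a smooth projective variety over a finite field. Tate's conjecture describes the image of the cycle class map, Beilinson's says that this map is injective, and Parshin's says that the higher Chow groups vanish. For special fibers of Shimura varieties, Xiao--Zhu \cite{XZ} obtained generic cases of the first one from a piece of the categorical local Langlands correspondence. Van den Hove \cite{vdH} extended their work to splitting models at ramified primes, and lifted this piece of the correspondence to motives, as a step towards the motivic correspondence asked for in \cite[Remark 4.41]{Zhu1}.

In this paper we lift the whole tame correspondence of \cite{Zhu2}. We then use it to treat all three conjectures at once, at generic Satake parameters, and also for singular special fibers.

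\subsection{The local theorem}

Let $G$ be any connected reductive group over a nonarchimedean local field $F$ with residue field $\mathbb F_q$, let $k=\overline{\mathbb F}_q$, and let $\BB=LG/\Ad_\sigma LG$ be the Kottwitz stack over $k$. In Definition \ref{def:tame} we introduce a category $\DM^{\tame}(\BB)$ of motives with rational coefficients, generated by affine Deligne--Lusztig inductions. Its definition involves no auxiliary prime. It is a module over the category $\DTM(k)$ of Tate motives. For $\ell\nmid q$, let $\rho$ be the $\ell$-adic realization.

\begin{thm}\label{intro:local}
For $A,B\in\DM^{\tame}(\BB)$ with $A$ compact, realization gives an isomorphism
\[\bigoplus_{n\in\IZ}\Hom(A,B(n))\otimes_\IQ\Ql\xrightarrow{\ \cong\ }\Hom(\rho A,\rho B).\]
If $G$ is unramified, there is consequently, for every $\ell\nmid q$, an equivalence
\[\DM^{\tame}(\BB)\otimes_{\DTM(k)}D(\Ql)\cong\IndCoh(\Loc^{\tame}_{G,\Ql})\]
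with ind-coherent sheaves on the stack of tame Langlands parameters.
\end{thm}

The first assertion is new, and the second follows by combining it with Zhu's $\ell$-adic equivalence. Surjectivity produces algebraic correspondences. Injectivity, which is what the applications need most, turns $\ell$-adic identities between them into rational equivalences.

\subsection{The global theorems}\label{ss:global}

For a $k$-variety $Z$, we write $\CH_i(Z,n)$ for the higher Chow groups tensored with $\Ql$, and $\mathrm H^{\BM}_*(Z)$ for $\ell$-adic Borel--Moore homology. Jannsen \cite[\S12]{Jan} has merged the three conjectures above into one statement for arbitrary varieties.
\begin{itemize}
\item[(J)] The map $\cl\colon\CH_i(Z,n)\to\mathrm H^{\BM}_{2i+n}(Z)(-i)$ is injective. Its image is the sum of the generalized eigenspaces of Frobenius whose eigenvalue is a root of unity.
\end{itemize}

Let $(\IG,\mathbb X)$ be a Hodge type Shimura datum with Hodge cocharacter $\mu$, let $p>2$, and assume that $G=\IG_{\IQ_p}$ has connected center. Let $\Gg$ be a parahoric model which is a connected stabilizer group scheme. Let $X$ be the perfection of the geometric special fiber of the canonical model \cite{PR} at level $K^p\Gg(\IZ_p)$, with $K^p$ sufficiently small. We assume that $X$ is proper, and put $d=\dim X$. We consider the following varieties $Z$ over $X$.
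\begin{itemize}
\item[(U)] $G$ is unramified and $\Gg$ is arbitrary. The variety $Z$ is $X$, or a locally closed union of Kottwitz--Rapoport strata, or more generally the pullback of any morphism of Tate type (Definition \ref{def:tatetype}), such as a Demazure resolution.
\item[(S)] $G$ is essentially unramified, $\Gg$ is very special, and $Z$ is the smooth special fiber of the splitting model, in the setting of \cite[\S9.1]{vdH}. This includes $Z=X$ at hyperspecial level.
\end{itemize}

Let $I$ be the inertia group, and let $\bJ=\mathcal O(\wG^I\sigma)^{\wG^I}$ be the spherical Hecke algebra over $\Ql$. Its $\Ql$-points $s$ are the Satake parameters. Fix $m>0$ such that $\sigma^m$ acts trivially on $\wG^I$. For $\lambda\in X^*(\wT^I)$ put $N\lambda=\sum_{j=0}^{m-1}\sigma^j\lambda$, and call $\lambda$ \emph{basic} if $N\lambda$ is orthogonal to the roots of $G$. If $s$ is represented by $t\sigma$ with $t\in\wT^I$, we write $N\lambda(s)$ for $N\lambda(t)$. Finally, let
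\[\Omega=\{x\in\Ql^\times\mid x^a\in q^\IZ\text{ for some }a>0\}.\]

\begin{dfn}
A parameter $s$ is \emph{generic} if $N\lambda(s)\notin\Omega$ for every non-basic $\lambda$. It is \emph{$\mu$-generic} if this holds for those non-basic $\lambda$ which are roots of $\wG^I$ or weights of the representation $V_\mu$. It is \emph{tempered} if, for some isomorphism $\Ql\cong\mathbb C$, we have $|N\lambda(s)|=1$ for all $\lambda$.
\end{dfn}

These conditions do not depend on $t$. The first two exclude a countable union of divisors. A subscript $s$ will denote localization at the maximal ideal $s\subset\bJ$.

\begin{thm}\label{intro:jannsen}
The algebra $\bJ$ acts on the Borel--Moore motive of $Z$, and hence on its higher Chow groups and its homology. Assume that $s$ is generic in case \textup{(U)}, and $\mu$-generic in case \textup{(S)}. Then \textup{(J)} holds for $Z$ after localization at $s$, for all $i$ and $n$. Moreover, $\CH_i(Z,n)_s$ is generated by classes supported on the basic Newton stratum.
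\end{thm}

\begin{cor}\label{intro:smooth}
If in addition $Z$ is smooth and proper, as it is in case \textup{(S)}, then:
\begin{enumerate}
\item \textup{(Tate)} every Tate class in $\mathrm H^{2i}(Z,\Ql(i))_s$ is algebraic;
\item \textup{(Beilinson)} the cycle class map is injective on $\CH^i(Z)_s$;
\item \textup{(Parshin)} $\CH^i(Z,n)_s=0$ for $n>0$.
\end{enumerate}
\end{cor}

Outside the middle dimension, genericity can be replaced by temperedness.

\begin{thm}\label{intro:tempered}
In case \textup{(S)}, we have $\CH_i(Z,n)_s=0$ for every tempered $s$, every $n$, and every $i\neq d/2$. In particular, if $d$ is odd, all higher Chow groups of $Z$ vanish at all tempered parameters.
\end{thm}

\begin{rmk}
We add some comments on the scope of these results.
\begin{enumerate}
\item The algebra $\bJ$ acts by excursion operators. At hyperspecial level they induce the usual Hecke operators on cohomology \cite{Wu}.
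\item The parameter $s$ need not occur in cohomology. For such $s$, Theorem \ref{intro:jannsen} asserts that the localized Chow groups vanish. Corollary \ref{cor:annihilator} gives a statement without localization.
\item We do not prove (J) at the remaining parameters. There, Tate classes that do not come from the basic locus can occur. We also do not describe the $\IQ$-structure of Theorem \ref{intro:local} in spectral terms.
\end{enumerate}
\end{rmk}

\subsection{Relation with previous work}

The results on the Tate conjecture in \cite{XZ,vdH} concern cohomology classes on smooth special fibers, and their surjectivity statements rely on trace formula comparisons. We use no trace formula, and we control rational equivalence. On the other hand, those papers compute the intersection matrix of the basic cycles, and their injectivity statement for these cycles needs less genericity than ours. Geometric Jacquet--Langlands correspondences for many more Shimura data were recently obtained in \cite{vHS}. Scholze \cite{Sch} has given a motivic version of the Fargues--Scholze construction, and further work on the motivic nature of Zhu's correspondence is announced in \cite{vdH}.

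Several of our ideas are borrowed. That Tate motives over $\overline{\mathbb F}_p$ give graded versions of sheaf categories is due to Soergel--Wendt \cite{SW}. Our computation of morphisms is an affine analogue of Lusztig's treatment of products of Deligne--Lusztig varieties \cite{Lus}, and uses pavings of convolution fibers as in \cite{Hai}. Killing Chow groups by a polynomial in Frobenius goes back to Soul\'e \cite{Sou}; see also \cite{Gei,Kah}. In those works the polynomial relation comes from curves, from finite-dimensionality of motives, or from conjectures. Here it comes from the Cayley--Hamilton theorem on the spectral side, like the congruence relation of \cite{XZ}.

\subsection{Outline}
In \S\ref{sec:local} we prove Theorem \ref{intro:local}. In \S\ref{sec:spectral} we deduce that a suitable polynomial in Frobenius factors through the basic locus of $\BB$. In \S\ref{sec:global} we transport this to Shimura varieties by means of the Igusa stack.

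\subsection{Notation}
All geometric objects are perfect and live over $k$. We omit perfections from the notation, and pfp means perfectly of finite presentation. Quotients are \'etale stacks. We fix $\sqrt q\in\Ql$ and an isomorphism $\Ql(1)\cong\Ql$ over $k$. The $k$-linear $q$-Frobenius endomorphism is denoted by $\varphi$. A thick subcategory is a full subcategory closed under shifts, cones and retracts.

Let $\bI\subset LG$ be a $\sigma$-stable Iwahori subgroup, $\bI^+$ its pro-unipotent radical, and $\bT=\bI/\bI^+$. Let $\widetilde W$ be the Iwahori--Weyl group over $\breve F$, whose elements we lift to $LG(k)$. We write $\Fl=LG/\bI=\bigsqcup_w\Fl_w$, and $\pos(x,y)\in\widetilde W$ for the relative position of $x,y\in\Fl$. Each orbit map $\bI^+\to\Fl_w$ has a section, given by a product of affine root groups \cite[Lemma 5.4]{vdH}.

\section{Tame motives on the Kottwitz stack}\label{sec:local}

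Throughout this section, $G$ is arbitrary, and motives have coefficients in a subfield $\Lambda\subset\Ql$.

\subsection{Recollections on motives}

We use the categories $\DM(-)$ of \'etale motives \cite{CD}, and $\Shv(-)$ of ind-constructible $\Ql$-sheaves, extended to perfect prestacks by means of $!$-pullback; see \cite{RS}, \cite[Appendix A]{vdH} and \cite[\S10]{Zhu2}. We write $\omega$ for dualizing objects, and $M^{\BM}(Z)\in\DM(k)$ for the $*$-pushforward of $\omega_Z$. Both theories have the following properties.
\begin{itemize}
\item Every $f^!$ preserves colimits, and $\omega$ is compact on any affine scheme.
\item If $f$ is representable and pfp, or ind-(pfp proper), there is a functor $f_*$ which commutes with $!$-pullback. In the second case it is left adjoint to $f^!$.
\item Pullback along a torsor under a connected pro-unipotent group is fully faithful.
\item On bounded stacks of local shtukas, representable pfp maps also admit $f^*$ and $f_!$, compatibly with pro-smooth pullback.
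\end{itemize}
The realization $\rho$ preserves colimits and commutes with all these functors.

A motive on a scheme is called \emph{Tate} if it lies in the thick subcategory generated by the $\Lambda(n)$. By Quillen's computation of $K_*(k)$, the group $\Hom_{\DM(k)}(\Lambda,\Lambda(n)[j])$ vanishes unless $n=j=0$. Hence, for a Tate motive $M$ over $k$,
\begin{equation}\label{eq:tate}
\bigoplus_n\Hom(\Lambda,M(n)[j])\otimes_\Lambda\Ql\xrightarrow{\ \cong\ }\mathrm H^j(\rho M).
\end{equation}

\subsection{Paved schemes}

We call a pfp scheme \emph{paved} if it has a finite filtration by closed subschemes whose successive differences are cells $\IA^a\times\IG_m^b$. Its Borel--Moore motive and its compactly supported motive are then Tate. On a cell, torsors under connected solvable affine groups are trivial, and abelian \'etale covers of degree prime to $p$ are disjoint unions of cells. Thus such torsors and covers of a paved scheme are paved.

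\begin{lem}\label{lem:conv}
For $v_1,\dots,v_t,v\in\widetilde W$, the convolution map $\Fl_{v_1}\widetilde\times\cdots\widetilde\times\Fl_{v_t}\to\Fl$ is a trivial fibration over $\Fl_v$, with paved fiber.
\end{lem}
\begin{proof}
A section $\Fl_v\to\bI^+$ trivializes the fibration. Using reduced decompositions, we may assume that each $v_j$ is a simple reflection or has length zero. We argue by induction on $t$, the case where $v_t$ has length zero being clear. Otherwise, the fiber over $v$ maps to the affine line $\{y\mid\pos(y,v)=v_t\}$. The Schubert cells cut this line either into one piece, or into a point and a copy of $\IG_m$. Over each piece, our fiber is the product of that piece with a fiber for $v_1,\dots,v_{t-1}$.
\end{proof}

\subsection{Deligne--Lusztig motives}

Let $\Sht=LG/\Ad_\sigma\bI$. The Newton map $\Nt\colon\Sht\to\BB$ is ind-(pfp proper), with fibers $\Fl$. For $w\in\widetilde W$ put
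\[P_w=\bI^+w\bI^+,\qquad\Sht_w=\bI w\bI/\Ad_\sigma\bI,\qquad\Sht_w^+=P_w/\Ad_\sigma\bI^+.\]
By Lang's theorem, twisted conjugation by $\bT$ is transitive on $\bI^+\backslash\bI w\bI/\bI^+\cong\bT$, with finite stabilizer $\bT_w$. So $\pi_w\colon\Sht_w^+\to\Sht_w$ is a torsor under $\bT_w$, which is abelian of order prime to $p$. Let $j_w\colon\Sht^+_w\to\Sht$ be the natural map, and set
\[\Delta_w=j_{w,!}\omega,\qquad\nabla_w=j_{w,*}\omega.\]

\begin{dfn}\label{def:tame}
The category $\DM_c^{\tame}(\BB)\subset\DM(\BB)$ is the thick subcategory generated by the $\Nt_*\nabla_w(n)$, for $w\in\widetilde W$ and $n\in\IZ$. Its closure under colimits is $\DM^{\tame}(\BB)$.
\end{dfn}

These generators need not have Tate stalks, since odd degree cohomology of Deligne--Lusztig varieties occurs in them. We will see that the morphisms between them are nevertheless computed by Tate motives.

\begin{lem}\label{lem:standard}
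Each $\nabla_w$ lies in the thick subcategory generated by the $\Delta_v(n)$.
\end{lem}
\begin{proof}
Let $A_v$ be the $*$-restriction of $\nabla_w$ to $\Sht_v$. By localization, it suffices to show that $A_v$ lies in the thick subcategory generated by the $\pi_{v,*}\omega(n)$. Now $A_v$ is a summand of $\pi_{v,*}\pi_v^!A_v$, and pullback from $\Sht_v^+$ to $P_v$ is fully faithful. So we must show that the pullback of $A_v$ to $P_v$ is built from twists of $\omega$.

Call a motive \emph{Kummer} if it lies in the thick subcategory generated by the $g_*\Lambda(n)$, with $g$ an abelian \'etale cover of degree prime to $p$. The pullback of $\nabla_w$ to $LG$ descends to $\Fl^+=LG/\bI^+$. Up to shift and twist, it is the $*$-extension $j_*L$ of the Kummer local system $L$ on $\bI w\bI/\bI^+$ defined by the Lang isogeny. We have to prove that the $*$-restriction of $j_*L$ to the affine space $P_v/\bI^+\cong\Fl_v$ is Tate.

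Let $D\to\Fl^+$ be the pullback of a Demazure resolution of $\Fl_{\le w}$. It is proper, and contains $\bI w\bI/\bI^+$ as the complement of a strict normal crossings divisor. As $L$ is tame, Abhyankar's lemma and purity describe the restriction of its $*$-extension to a stratum of $D$: it is an iterated extension of shifts and twists of the inertia invariants of $L$. In particular it is Kummer. The strata are the $\bT$-torsors over the convolution products of Schubert cells attached to subwords. By Lemma \ref{lem:conv}, the part of a stratum lying over $P_v/\bI^+$ is $\Fl_v\times C$, with $C$ paved. Abelian covers of $\Fl_v\times C$ of degree prime to $p$ come from $C$. Hence the $!$-pushforward to $\Fl_v$ of a Kummer motive on $\Fl_v\times C$ is Tate. We conclude by proper base change.
\end{proof}

\begin{thm}\label{thm:degrade}
Every $A\in\DM_c^{\tame}(\BB)$ is compact, and so is $\rho A$. For $B\in\DM^{\tame}(\BB)$, the map
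\[\bigoplus_n\Hom(A,B(n))\otimes_\Lambda\Ql\to\Hom(\rho A,\rho B)\]
is an isomorphism.
\end{thm}
\begin{proof}
Let $a_w\colon P_w\to\BB$ be the natural map. By adjunction, and since $P_w\to\Sht_w^+$ is an $\bI^+$-torsor, we have in both sheaf theories
\begin{equation}\label{eq:corep}
\Hom(\Nt_*\Delta_w,B)=\Hom_{P_w}(\omega,a_w^!B).
\end{equation}
As $P_w$ is an affine scheme, $\Nt_*\Delta_w$ is compact. With Lemma \ref{lem:standard}, this proves the first assertion. It also reduces the second one to $A=\Nt_*\Delta_w$ and $B=\Nt_*\nabla_{w'}[j]$.

We have $P_w\times_\BB\Sht=P_w\times\Fl$, where the projection to $\Sht$ sends $(b,g\bI)$ to $g^{-1}b\sigma(g)$. Apply base change, and filter $\Fl$ by Schubert cells. Then $a_w^!\Nt_*\nabla_{w'}$ becomes a filtered colimit of finite extensions of objects $f_{u,*}\omega$, for $u\in\widetilde W$. Here the source of $f_u\colon W_u^+\to P_w$ is a $\bT_{w'}$-torsor over
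\[W_u=\{(b,x)\in P_w\times\Fl_u\mid\pos(x,b\sigma(x))=w'\}.\]
Choose a congruence subgroup $\mathbf K\subset\bI^+$, normal in $\bI$, which acts trivially on $\Fl_{\sigma(u)}$ and is so small that the torsor descends to $W_u/\mathbf K$. Since $P_w/\mathbf K$ is pfp and smooth, $\Hom_{P_w}(\omega,f_{u,*}\omega(n)[j])$ is computed by $M^{\BM}(W_u^+/\mathbf K)$, up to a fixed shift and twist. The same holds after realization. By \eqref{eq:tate}, it is therefore enough to show that $W_u/\mathbf K$ is paved.

Let $x\mapsto g_x$ be a section of $\bI^+\to\Fl_u$. The substitution $b'=g_x^{-1}b\sigma(g_x)$ gives
\[W_u/\mathbf K\cong\Fl_u\times W',\qquad W'=\{b'\in P_w/\mathbf K\mid\pos(u,b'\sigma(u))=w'\}.\]
Sending $b'$ to $(b'\bI,b'\sigma(u)\bI)$ maps $W'$ to
\[C=\{(y,y')\in\Fl^2\mid\pos(1,y)=w,\ \pos(y,y')=\sigma(u),\ \pos(y',u)=w'^{-1}\}.\]
The map $P_w\to\Fl_w$ is an $\bI^+$-torsor, and $\bI^+$ is transitive on $\Fl_{\sigma(u)}$. So $W'\to C$ is a torsor under the connected unipotent group $(\bI^+\cap\sigma(u)\bI\sigma(u)^{-1})/\mathbf K$. Finally, $C$ is a fiber of a convolution map, so it is paved by Lemma \ref{lem:conv}.
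\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:local}]
The first part is Theorem \ref{thm:degrade} for $\Lambda=\IQ$. The colimit closure $\DTM(k)$ of the Tate motives is the derived category of graded $\IQ$-vector spaces. So the left hand side of the isomorphism computes morphisms in $\DM^{\tame}(\BB)\otimes_{\DTM(k)}D(\Ql)$, and this category embeds fully faithfully into $\Shv(\BB)$. Its image is generated by the affine Deligne--Lusztig inductions $\rho\Nt_*\nabla_w$. We conclude by Theorem \ref{thm:zhu}(1) below.
\end{proof}

We will use Theorem \ref{thm:degrade} to lift factorizations.

\begin{cor}\label{cor:lift}
Let $\mathcal D\subset\DM_c^{\tame}(\BB)$ be a thick subcategory stable under twists, and $f\colon A\to B$ a morphism in $\DM_c^{\tame}(\BB)$. If $\rho(f)$ factors through the thick subcategory generated by $\rho\mathcal D$, then $f$ factors through an object of $\mathcal D$.
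\end{cor}
\begin{proof}
Since $\mathcal D$ consists of compact objects, there is a triangle $B'\to B\to B''$ in $\DM^{\tame}(\BB)$, with $B'$ a filtered colimit of objects of $\mathcal D$ and $B''$ right orthogonal to $\mathcal D$. By Theorem \ref{thm:degrade}, $\rho B''$ is right orthogonal to $\rho\mathcal D$. So the composite $A\to B''$ has zero realization, and vanishes by the same theorem. Thus $f$ lifts to $B'$, and we conclude by compactness of $A$.
\end{proof}

\subsection{Frobenius}

Let $\Gg$ be a parahoric model with $\bI\subset L^+\Gg$, and consider the maps
\[\BB\xleftarrow{\ \Nt\ }\Sht_\Gg=LG/\Ad_\sigma L^+\Gg\xrightarrow{\ \delta\ }\Hck_\Gg=L^+\Gg\backslash LG/L^+\Gg.\]
For a motive or a sheaf $A$ on $\Hck_\Gg$, put $E(A)=\Nt_*\delta^!A$.

\begin{dfn}\label{def:tatetype}
A representable pfp morphism $y\colon Y\to\Hck_\Gg$, with bounded image and defined over a finite field, is \emph{of Tate type} if $y_*\omega_Y$ is stratified Tate for the Schubert stratification. We then write $E_Y=E(y_*\omega_Y)$.
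\end{dfn}

Locally closed unions of Schubert cells, Demazure resolutions and splitting Schubert varieties are of Tate type; see \cite[Theorem 3.7]{vdH2} and \cite[\S5]{vdH}.

The motive $E_Y$ lies in $\DM_c^{\tame}(\BB)$. Indeed, $g\colon\Sht\to\Sht_\Gg$ is a bundle of flag varieties, so $A=\delta^!y_*\omega$ is a summand of $g_*g^!A$. Moreover, $g^!A$ comes from a stratified Tate motive on $\bI\backslash LG/\bI$. It is thus built from twists of the $*$-extensions of the $\omega_{\Sht_w}$, and these are summands of the $\nabla_w$.

The identity $\sigma(b)=b^{-1}\cdot b\cdot\sigma(b)$ identifies the endomorphism $\varphi$ of $\BB$ with the identity. Consequently, a Weil structure $\varphi^r_*A\cong A$ induces an automorphism $\Fr^r$ of $E(A)$, which is natural in $A$. In particular, $E_Y$ has an automorphism $\Fr^r$ for all sufficiently divisible $r$. It is induced by the automorphism $\varphi^r$ of the $\BB$-stack $\Sht_\Gg\times_{\Hck_\Gg}Y$.

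\begin{lem}\label{lem:frob}
Let $Y$ and $Y'$ be of Tate type, possibly for different parahorics.
\begin{enumerate}
\item Conjugation by $\Fr^r$ is locally finite on $\Hom^*(\rho E_{Y'},\rho E_Y)$, with eigenvalues in $\Omega$.
\item The same holds with $\rho E_{Y'}$ replaced by $E(A)$, where $A$ is a constructible Weil complex on $\bI\backslash LG/\bI$ whose Frobenius eigenvalues on costalks lie in $\Omega$.
\item An endomorphism of $\rho E_Y$ which commutes with $\Fr^r$ is the realization of a unique element of $\End(E_Y)\otimes_\Lambda\Ql$.
\end{enumerate}
\end{lem}
\begin{proof}
By construction, conjugation by $\Fr^r$ is the Galois action on morphisms. By \eqref{eq:corep} and continuity of $\DM$, any morphism $f\colon E_{Y'}\to E_Y(n)[j]$ is defined over a finite field. So for $r$ sufficiently divisible, depending on $f$, we have
\[\Fr^r\circ\rho(f)=q^{-rn}\rho(f)\circ\Fr^r,\]
where the scalar comes from our trivialization of $\Ql(n)$. Now (1) and (3) follow from Theorem \ref{thm:degrade}. In (2), the complex $A$ is, after enlarging $r$, an iterated extension of shifts of $*$-extensions of dualizing sheaves of Schubert cells, with Weil structures rescaled by elements of $\Omega$. So (2) follows from (1).
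\end{proof}

\section{The spectral action at generic parameters}\label{sec:spectral}

From now on $\Lambda=\Ql$ and $F=\IQ_p$. We are in the local version of one of the two cases of \S\ref{ss:global}. In case (U), $Y$ is any morphism of Tate type. In case (S), $Y$ is the splitting Hecke stack bounded by $\mu$. Replacing $\mu$ by its dual, as some conventions require, affects none of our statements.

\subsection{Recollections on the spectral side}

For a representation $V$ of $\wG$, let $\widetilde V$ be the associated vector bundle on $\wG^I\sigma/\wG^I$. It has a tautological automorphism $\gamma$, which acts at the point $g\sigma$ by $(g\sigma)^m\in\wG^I$. For unramified $G$, the stack of unipotent parameters
\[\Loc^{\mathrm{unip}}=\{(g\sigma,e)\in\wG\sigma\times\operatorname{Lie}\wG\mid\Ad_{g\sigma}e=qe\}/\wG\]
is open and closed in $\Loc^{\tame}$, and maps to $\wG\sigma/\wG$. It carries the coherent Springer sheaf $\Spr$, which is the pushforward of the structure sheaf of the analogous derived stack for $\widehat B$.

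We use two $\ell$-adic results. In the first one, the unipotent part of the equivalence is constructed as the Frobenius trace of Bezrukavnikov's equivalence \cite{Bez}, and (2) and (3) express this.

\begin{thm}[Zhu {\cite[Theorem 1.1, \S\S4--5]{Zhu2}}]\label{thm:zhu}
Let $G$ be unramified over a nonarchimedean local field.
\begin{enumerate}
\item The subcategory $\Shv^{\tame}(\BB)$ of depth zero sheaves is generated by the affine Deligne--Lusztig inductions, and is equivalent to $\IndCoh(\Loc^{\tame}_{G,\Ql})$.
\item For constructible $A$ on $\Hck_\Gg$, the sheaf $E(A)$ corresponds to a coherent complex on $\Loc^{\mathrm{unip}}$.
\item Let $\mathcal Z(V)$ be the central sheaf of $V$ on $\bI\backslash LG/\bI$. It is a Weil sheaf with Frobenius eigenvalues in $\Omega$, and $E(\mathcal Z(V))$ corresponds to $\widetilde V\otimes\Spr$. On any open substack where $e$ vanishes, $\Fr^m$ corresponds to $\gamma^{\pm1}\otimes\mathrm{id}$, up to a scalar in $\Omega$.
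\end{enumerate}
\end{thm}

\begin{thm}[Xiao--Zhu {\cite[\S6]{XZ}}, van den Hove {\cite[Theorem 1.5, \S7.4]{vdH}}]\label{thm:xz}
In case \textup{(S)}, there is a $\Ql$-linear functor from the full subcategory of vector bundles $\widetilde V$ on $\wG^I\sigma/\wG^I$ to the homotopy category of $\Shv(\BB)$. It sends $\widetilde V$ to $E(\operatorname{Sat}(V))$, and $\gamma^{\pm r/m}$ to the Frobenius automorphism for the weight zero Weil structure, when $r$ is sufficiently divisible.
\end{thm}

The target category in these references has cohomological correspondences on $\Sht_\Gg\times_\BB\Sht_\Gg$ as morphisms. By adjunction and base change, these are the morphisms between the pushforwards to $\BB$. The functor is defined by a creation map, a partial Frobenius and an annihilation map; for the tautological morphism only the Frobenius remains \cite[\S6.3]{XZ}. The signs in the exponents depend on conventions and play no role.

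In case (S) we have $\rho E_Y=E(\operatorname{Sat}(V_\mu))[d](d/2)$, so that
\begin{equation}\label{eq:taut}
\Fr^r=q^{rd/2}\gamma^{\pm r/m}\quad\text{on }\rho E_Y.
\end{equation}

In both cases, $\bJ$ acts on $\rho E_Y$ by multiplication on the spectral side. This action commutes with $\Fr^r$. In case (U) it commutes with every morphism, and in case (S) we use \eqref{eq:taut}. By Lemma \ref{lem:frob}(3), it lifts uniquely to a ring homomorphism
\begin{equation}\label{eq:action}
\bJ\to\End_{\DM(\BB)}(E_Y),
\end{equation}
whose image commutes with $\Fr^r$.

\subsection{Localization at a generic parameter}

A central cocharacter $\tau\in X_*(Z_G)$ is a character of $\wG$, and so defines a line bundle $\widetilde\tau$. It also defines a zero-dimensional closed Schubert cell, and we denote the corresponding motive by $E_\tau$. We form it at Iwahori level in case (U), and at level $\Gg$ in case (S). Then $\rho E_\tau$ corresponds to $\widetilde\tau\otimes\Spr$, respectively to $\widetilde\tau$. Let $\mathcal D$ be the thick subcategory generated by all $E_\tau(n)$. Its objects are supported on the basic locus of $\BB$.

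Let $W_0$ be the relative Weyl group, so that $\bJ=\mathcal O(\wT^I/(\sigma-1)\wT^I)^{W_0}$. Let $\mathcal X_s$ be the base change of $\wG^I\sigma/\wG^I$ to $\Spec\bJ_s$.

\begin{lem}\label{lem:gerbe}
Assume that $N\alpha(s)$ is not a root of unity for any root $\alpha$ of $\wG^I$. Then every coherent complex $\mathcal F$ on $\mathcal X_s$ has a functorial decomposition $\mathcal F=\mathcal F'\oplus\mathcal F''$ with the following properties.
\begin{enumerate}
\item $\mathcal F'$ lies in the thick subcategory generated by the $\widetilde\tau$. If $\mathcal F$ is a vector bundle, $\mathcal F'$ is a direct sum of such line bundles.
\item $\mathcal F''$ lies in the thick subcategory generated by $\widetilde V''$, for some $V$.
\item For $a\in\IZ$, the automorphism $\gamma^a$ of $\widetilde V''$ is annihilated by $\prod_\lambda(x-(N\lambda)^a)\in\bJ[x]$. The product runs over the non-basic weights of $V$, with multiplicities.
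\end{enumerate}
\end{lem}
\begin{proof}
Represent $s$ by $t\sigma$. No root has a torsion value on $(t\sigma)^m$, so the centralizer of this element in $\wG^I$ is $\wT^I$. Hence $\wT^I\sigma/\wT^I\to\wG^I\sigma/\wG^I$ is a $W_0$-torsor over $\mathcal X_s$. It follows that $\bJ_s$ is regular, and that $\mathcal X_s$ is a gerbe over $\Spec\bJ_s$, banded by a form of the diagonalizable group $(\wT^I)^\sigma$. Its category of coherent complexes is thus a direct sum, indexed by the $W_0$-orbits in $X^*(\wT^I)_\sigma$. Let $\mathcal F'$ be the part indexed by classes of basic characters, and $\mathcal F''$ the rest.

Write $\Gamma_F$ for the absolute Galois group. The group $X_*(T_{\mathrm{ad}})_{\Gamma_F}$ is torsion free, because $\Gamma_F$ permutes the fundamental coweights. So a basic $\lambda$ has trivial image in it. As $Z_G$ is connected, the sequence
\[X_*(Z_G)\to X_*(T)_{\Gamma_F}\to X_*(T_{\mathrm{ad}})_{\Gamma_F}\]
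is exact, and the class of $\lambda$ is the class of some $\tau$. The corresponding summand of the category consists of the $\widetilde\tau\otimes M$, with $M$ a perfect complex over the local ring $\bJ_s$. This gives (1).

Each summand of the category is the category of perfect modules over an Azumaya algebra over a finite \'etale $\bJ_s$-algebra. It is generated by any vector bundle in it which contains every character of the orbit. So (2) holds for any $V$ whose weights meet the finitely many orbits occurring in $\mathcal F$. Finally, (3) is the Cayley--Hamilton theorem.
\end{proof}

\begin{prop}\label{prop:factor}
Let $s$ be generic in case \textup{(U)}, and $\mu$-generic in case \textup{(S)}. For every sufficiently divisible $r$, there is a polynomial $Q\in\bJ[x]$ such that:
\begin{enumerate}
\item for every $\zeta\in\Omega$, the element $Q(\zeta)\in\bJ$ does not vanish at $s$;
\item the endomorphism $Q(\Fr^r)$ of the motive $E_Y$ factors through an object of $\mathcal D$.
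\end{enumerate}
\end{prop}
\begin{proof}
By Corollary \ref{cor:lift}, it suffices to obtain (2) after realization. We may then work on the spectral side. We may also work over $\mathcal X_s$, since denominators can be cleared by multiplying $Q$ by an element of $\bJ$ which does not vanish at $s$. Note that $\Omega$ is a group which contains all roots of its elements.

In case (S), let $Q$ be the polynomial of Lemma \ref{lem:gerbe}(3) for $V_\mu$ and $a=\pm r/m$, with its variable rescaled according to \eqref{eq:taut}. It satisfies (1) because $s$ is $\mu$-generic. Moreover $Q(\Fr^r)$ vanishes on $\widetilde V_\mu''$, so it factors through $\widetilde V_\mu'$, which is a sum of line bundles $\widetilde\tau$.

Now consider case (U). The eigenvalues of $\Ad_{(t\sigma)^m}$ on $\operatorname{Lie}\wG$ are $1$ and the $N\alpha(s)$, and none of them is $q^m$. So $e$ vanishes over a neighbourhood of $s$, and the localization of $\Loc^{\mathrm{unip}}$ is $\mathcal X_s$. There, $\Spr$ is the pushforward of the structure sheaf along the $W_0$-torsor in the proof of Lemma \ref{lem:gerbe}. The band acts trivially on it, so it is free. Let $\mathcal F=\mathcal F'\oplus\mathcal F''$ correspond to $\rho E_Y$. By Lemma \ref{lem:gerbe}(1), it suffices to find $Q$ satisfying (1) with $Q(\Fr^r)=0$ on $\mathcal F''$.

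Choose $V$ such that $\mathcal F''$ lies in the thick subcategory generated by $\mathcal C=\widetilde V''\otimes\Spr$. Consider the finitely generated $\bJ_s$-module
\[H=\Hom^*(\mathcal C,\mathcal F''),\]
which is a summand of $\Hom^*(E(\mathcal Z(V)),\rho E_Y)_s$. Let $f_1$ be postcomposition with $\Fr^r$ on $\mathcal F''$, and let $f_2$ be precomposition with $\Fr^r$ on $\mathcal C$. These are commuting $\bJ_s$-linear automorphisms of $H$.

By Lemma \ref{lem:frob}(2) and finite generation, $f_1f_2^{-1}$ is annihilated by a polynomial over $\Ql$ with roots in $\Omega$. By Theorem \ref{thm:zhu}(3) and Lemma \ref{lem:gerbe}(3), $f_2$ is annihilated by a polynomial $R\in\bJ[x]$. This polynomial satisfies (1), because $s$ is generic. So $H$ has a finite filtration, stable under $f_1$ and $f_2$, with $f_1=\zeta_jf_2$ on the $j$-th graded piece for some $\zeta_j\in\Omega$. Then $Q_0(x)=\prod_jR(\zeta_j^{-1}x)$ satisfies (1), and $Q_0(f_1)=0$.

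In other words, the endomorphism $Q_0(\Fr^r)$ of $\mathcal F''$ kills every morphism from a shift of $\mathcal C$. By induction on $b$, its $b$-th power kills every morphism from a $b$-step extension of sums of shifts of $\mathcal C$. As $\mathcal F''$ is a retract of such an extension, $Q=Q_0^b$ works for large $b$.
\end{proof}

\section{Chow groups of special fibers}\label{sec:global}

We return to the setting of \S\ref{ss:global}, so that $Z=X\times_{\Hck_\Gg}Y$. The passage from $\BB$ to $X$ rests on the following result.

\begin{thm}[Daniels--van Hoften--Kim--Zhang {\cite[\S\S5--6]{DvHKZ}}]\label{thm:igusa}
There is a perfect stack $\Igs$ and a cartesian square
\[\begin{CD}X@>>>\Sht_{\Gg,\preccurlyeq\mu}\\@VfVV@VV{\Nt}V\\ \Igs@>{\nu}>>\BB.\end{CD}\]
The Frobenius of $\Igs$ is identified with the identity, compatibly with the same identification on $\BB$. The fiber of $\nu$ over a basic point $b$ is a profinite set, with finitely many orbits under any compact open subgroup of $J_b(\IQ_p)$.
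\end{thm}

Here $\Igs$ parametrizes the points of $X$ up to $p$-power quasi-isogeny. Its Frobenius is trivialized by the Frobenius isogeny, and its nonempty fibers are the Igusa varieties.

\subsection{From local to global motives}

Let $\pi\colon\Igs\to\Spec k$ be the structure map. Consider the motives $A\in\DM(\BB)$ for which the functor $\Hom(\nu^!A,\pi^!(-))$ on $\DM(k)$ is corepresentable, say by $\Gamma(A)$. They form a thick subcategory stable under twists. On it, $\Gamma$ is an exact functor which commutes with twists. Let $\iota$ be the closed immersion of the basic locus into $\BB$.

\begin{lem}\label{lem:gamma}
\begin{enumerate}
\item We have $\Gamma(E_Y)=M^{\BM}(Z)$, and $\Gamma(\Fr^r)$ is the pushforward $\varphi^r_*$.
\item We have $\Gamma(\iota_*\iota^!E_Y)=M^{\BM}(Z_{\mathrm{bas}})$, where $Z_{\mathrm{bas}}\subset Z$ is the basic Newton stratum.
\item For $A\in\mathcal D$, the motive $\Gamma(A)$ exists and is Tate.
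\end{enumerate}
\end{lem}
\begin{proof}
Let $z\colon Z\to X$ be the projection. By base change, $\nu^!E_Y=f_*z_*\omega_Z$. Since $f$ is ind-proper and $X$ is proper, adjunction gives
\[\Hom(f_*z_*\omega_Z,\pi^!M)=\Hom(z_*\omega_Z,(\pi f)^!M)=\Hom(M^{\BM}(Z),M).\]
The map $\Gamma(\Fr^r)$ is induced by the automorphism $\mathrm{id}\times\varphi^r$ of $Z=\Igs\times_\BB(\Sht_\Gg\times_{\Hck_\Gg}Y)$. By Theorem \ref{thm:igusa}, this is the Frobenius of $Z$. This proves (1), and the same computation gives (2).

For (3) we may take $A=E_\tau$. By Lang's theorem, the corresponding stack of shtukas is the classifying stack of a compact open subgroup of $J_b(\IQ_p)$, where $b$ is the basic class defined by $\tau$. Its pullback to $\Igs$ is a finite groupoid by Theorem \ref{thm:igusa}. As above, $\Gamma(E_\tau)$ is the motive of this groupoid, which is a finite sum of copies of $\Lambda$.
\end{proof}

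Applying $\Gamma$ to \eqref{eq:action}, we get an action of $\bJ$ on $M^{\BM}(Z)$ which commutes with Frobenius. Hence $\bJ$ acts on
\[\CH_i(Z,n)=\Hom(\Lambda(i)[2i+n],M^{\BM}(Z))\quad\text{and}\quad\mathrm H_j^{\BM}(Z)=\mathrm H^{-j}(\rho M^{\BM}(Z)),\]
and the cycle class map is $\bJ$-linear. Recall that every class in $\CH_i(Z,n)$ is defined over some $\mathbb F_{q^r}$, and that $\varphi^r_*$ then multiplies it by $q^{ri}$ \cite{Sou,Gei}.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{intro:jannsen}]
Take $r$ and $Q$ as in Proposition \ref{prop:factor}, and put $u=Q(\varphi^r_*)\in\End(M^{\BM}(Z))$. Consider the total cycle class map
\[\cl\colon C=\bigoplus_{i,n}\CH_i(Z,n)\longrightarrow H=\bigoplus_j\mathrm H^{\BM}_j(Z).\]
By Proposition \ref{prop:factor}(2) and Lemma \ref{lem:gamma}, the endomorphism $u$ factors through a Tate motive. For a Tate motive the total cycle class map is bijective, by \eqref{eq:tate}. Therefore
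\begin{equation}\label{eq:kills}
u(\ker\cl)=0,\qquad u(H)\subset\cl(C).
\end{equation}

The action of $\varphi_*^r$ on $C$ is locally finite and semisimple, and its eigenvalues on $\CH_i(Z,n)$ are $q^{ri}$ times roots of unity. So $\cl(C)$ lies in the sum $H^\Omega$ of the generalized eigenspaces of $\varphi^r_*$ with eigenvalue in $\Omega$. On the generalized $\zeta$-eigenspace of $C$ or of $H^\Omega$, the operator $u$ is the sum of $Q(\zeta)$ and a commuting nilpotent operator. By Proposition \ref{prop:factor}(1), $u$ is thus invertible on $C_s$ and on $H^\Omega_s$. Now \eqref{eq:kills} shows that
\[\cl\colon C_s\xrightarrow{\ \cong\ }H_s^\Omega.\]
In degree $2i+n$, the part of this isomorphism where the eigenvalues are $q^{ri}$ times roots of unity is the statement (J) localized at $s$.

Finally, objects of $\mathcal D$ are supported on the basic locus, so every morphism from one of them to $E_Y$ factors through $\iota_*\iota^!E_Y$. By Lemma \ref{lem:gamma}(2), $u$ factors through $M^{\BM}(Z_{\mathrm{bas}})\to M^{\BM}(Z)$. As $u$ is surjective on $C_s$, the last assertion follows.
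\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:smooth}]
By Poincar\'e duality, (1) and (2) are the case $n=0$ of Theorem \ref{intro:jannsen}. By Deligne's theorem, $\mathrm H^{\BM}_{2i+n}(Z)(-i)$ is pure of weight $-n$. For $n>0$ it therefore has no Frobenius eigenvalue which is a root of unity, and this gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:tempered}]
Let $c\in\CH_i(Z,n)$, and choose $r$ so divisible that $c$ is defined over $\mathbb F_{q^r}$ and \eqref{eq:taut} holds. Let
\[R(x)=\prod_\lambda\bigl(x-q^{rd/2}(N\lambda)^{\pm r/m}\bigr)\in\bJ[x],\]
where $\lambda$ runs over all weights of $V_\mu$. By \eqref{eq:taut} and the Cayley--Hamilton theorem, $R(\Fr^r)$ vanishes on $\rho E_Y$. By Theorem \ref{thm:degrade} it vanishes on $E_Y$, and hence on $M^{\BM}(Z)$. So the element $R(q^{ri})\in\bJ$ annihilates $c$. If $s$ is tempered, all roots of $R$ at $s$ have absolute value $q^{rd/2}$. For $i\ne d/2$, it follows that $R(q^{ri})$ does not vanish at $s$, and $c$ becomes zero in the localization.
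\end{proof}

We end with a consequence for the Chow groups themselves.

\begin{cor}\label{cor:annihilator}
Let $Z$ be as in \textup{(U)} or \textup{(S)}, with its model $Z_0$ over a finite field, and fix $i\in\IZ$. Then a single nonzero element of $\bJ$ annihilates all homologically trivial classes in $\CH_i(Z_0,n)\subset\CH_i(Z,n)$, for all $n$. If $Z$ is smooth and proper, it annihilates all of $\CH_i(Z_0,n)$ for $n>0$.
\end{cor}
\begin{proof}
Generic parameters exist, since $\Ql$ is uncountable. Apply Proposition \ref{prop:factor} to one of them, with $r$ such that $\mathbb F_{q^r}$ contains the field of definition of $Z_0$. Then $u$ acts on $\CH_i(Z_0,n)$ as the nonzero element $Q(q^{ri})\in\bJ$, and we conclude by \eqref{eq:kills}. If $Z$ is smooth and proper, all classes with $n>0$ are homologically trivial by purity.
\end{proof}

\begin{thebibliography}{DvHKZ}
\bibitem[Bez]{Bez} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).
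\bibitem[CD]{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{\'Etale motives}, Compos. Math. 152 (2016).
\bibitem[DvHKZ]{DvHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[Gei]{Gei} T.~Geisser, \emph{Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$}, $K$-Theory 13 (1998).
\bibitem[Hai]{Hai} T.~Haines, \emph{Cellular pavings of fibers of convolution morphisms}, \'Epijournal G\'eom. Alg\'ebrique (2025).
\bibitem[Jan]{Jan} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.
\bibitem[Kah]{Kah} B.~Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'ENS 36 (2003).
\bibitem[Lus]{Lus} G.~Lusztig, \emph{Representations of finite Chevalley groups}, CBMS Regional Conf. Ser. 39, AMS, 1978.
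\bibitem[PR]{PR} G.~Pappas and M.~Rapoport, \emph{$p$-adic shtukas and Shimura varieties}, Camb. J. Math. 12 (2024).
\bibitem[RS]{RS} T.~Richarz and J.~Scholbach, \emph{The intersection motive of the moduli stack of shtukas}, Forum Math. Sigma 8 (2020).
\bibitem[Sch]{Sch} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[SW]{SW} W.~Soergel and M.~Wendt, \emph{Perverse motives and graded derived category $\mathcal O$}, J. Inst. Math. Jussieu 17 (2018).
\bibitem[Sou]{Sou} C.~Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).
\bibitem[vdH]{vdH} T.~van den Hove, \emph{Cycles on splitting models of Shimura varieties}, arXiv:2603.08870.
\bibitem[vdH2]{vdH2} T.~van den Hove, \emph{The integral motivic Satake equivalence for ramified groups}, arXiv:2404.15694.
\bibitem[vHS]{vHS} P.~van Hoften and J.~Sempliner, \emph{A geometric Jacquet--Langlands correspondence for Shimura varieties}, arXiv:2609.08549.
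\bibitem[Wu]{Wu} Z.~Wu, \emph{$S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas}, arXiv:2110.10350.
\bibitem[XZ]{XZ} L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem[Zhu1]{Zhu1} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.
\bibitem[Zhu2]{Zhu2} X.~Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.
\end{thebibliography}
\end{document}
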